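# The sharp regularity threshold for small global solutions of cubic quasilinear Schrödinger equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove small data global well-posedness and scattering in the endpoint space $B^{(n+1)/2}_{2,1}(\mathbb R^n)$, $n\ge2$, for all cubic quasilinear Schrödinger equations, elliptic or ultrahyperbolic. In two dimensions this removes the conservative hypothesis of Ifrim–Tataru and Ifrim–Pineau–Tataru. We also show that the threshold is sharp: for a generic equation, generic small data in $H^{(n+1)/2}$ have no solution in that space on any time interval.

## 1. Results

Let $n\ge2$. We consider
$$iu_t+\partial_j\big(g^{jk}(u)\partial_ku\big)=N(u,\nabla u),\qquad u(0)=u_0, \tag{1}$$
$$iu_t+g^{jk}(u,\nabla u)\partial_j\partial_ku=N(u,\nabla u),\qquad u(0)=u_0. \tag{2}$$
Here $g$ and $N$ are smooth, $g$ is real symmetric, and $G=g(0)$ is invertible. The equations are *cubic*: $h=g-G$ vanishes to second order at the origin, and $N$ to third order. In (1), $N$ is a polynomial of degree at most two in $\nabla u,\nabla\bar u$, and $u$ may take values in $\mathbb C^d$. After a linear change of variables, $G=\operatorname{diag}(\pm1)$. Put
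$$\Delta_G=G^{jk}\partial_j\partial_k,\qquad \alpha=\tfrac{n-1}2,\qquad s_0=\tfrac{n+1}2,\qquad B=B^{s_0}_{2,1}.$$

### Previous results

Local well-posedness of (1) in $H^s$, $s>s_0+1$, is due to Marzuola–Metcalfe–Tataru [MMT] for small data and to Pineau–Taylor [PT] for large nontrapping data in any signature.

The best general small data results are those of Ifrim–Tataru [IT] for definite $G$ and Ifrim–Pineau–Tataru [IPT] for arbitrary $G$. They prove local well-posedness in $H^s$ for $s>s_0$. They prove global well-posedness and scattering in three cases:

- $n\ge3$ and $s>s_0$;
- $n=2$ and $s\ge2$;
- $n=2$, $s>3/2$, and the equation is *conservative*, meaning that its phase-invariant cubic symbol is real on the diagonal.

The recent paper [IPT2] quotes the second case, for definite $G$, with $s\ge7/4$. For general two-dimensional equations and $3/2<s<2$, [IPT] gives lifespan $\gtrsim\epsilon^{-6}$ for data of size $\epsilon$. Conjecture 4 of [IPT] asserts that the range $s>s_0$ is generically sharp, except possibly for the endpoint. Special geometric equations can behave better; see [LSZZ] for the skew mean curvature flow.

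### New results

**Theorem 1.** Fix $s_1>s_0$. There is $\varepsilon_0>0$ such that each $u_0$ in $\mathcal B=\{\|u_0\|_B<\varepsilon_0\}$ generates a global solution $u$ of (1) with the following properties. Let $Z$ be $B$, or $H^s$ with $s_0<s\le s_1$.

1. The map $u_0\mapsto u$ is continuous from $\mathcal B\cap Z$ to $C_b(\mathbb R;Z)$, and $\|u\|_{L^\infty Z}\lesssim\|u_0\|_Z$.
2. Two such solutions satisfy $\|u-\tilde u\|_{L^\infty L^2}\lesssim\|u_0-\tilde u_0\|_{L^2}$.
3. If $u_0\in H^\infty$, then $u\in C(\mathbb R;H^{n+3})$. Every solution in $C(I;H^{n+3})$ with datum $u_0\in\mathcal B$ equals $u$. Thus $u$ is the unique limit of regular solutions.
4. If $u_0\in Z$, the limits $\lim_{t\to\pm\infty}e^{-it\Delta_G}u(t)$ exist in $Z$ and depend continuously on $u_0$.
5. $\sum_\lambda\lambda^{s_0-(n-1)/4}\|P_\lambda u\|_{L^4(\mathbb R^{1+n})}\lesssim\|u_0\|_B$.

The same holds for (2), with every regularity index raised by one.

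Since $H^s\subset B$ for $s>s_0$, every two-dimensional cubic equation (1) has global scattering solutions for small $H^s$ data, for every $s>3/2$. The endpoint $B$ is new in every dimension and signature, even locally in time. For $n=2$, item 5 halves the loss of $1/2$ derivative in the $L^4$ estimate of [IPT].

For the converse, consider scalar equations (1). Using Wirtinger derivatives, define
$$b^j(z,p)=\partial_zg^{jk}(z)p_k-\partial_{p_j}N(z,p),\qquad \beta(z,p,\xi)=\operatorname{Re}\,\xi\cdot\big(b(z,p)-b(z,0)\big).$$
The function $\beta$ is real-linear in $p$. Call (1) *amplifying* if there are arbitrarily small $z\in\mathbb C$ for which one can find a unit vector $\xi$, a vector $\theta\in\mathbb R^n$, and a smooth curve $\zeta$ in $\mathbb C$ with $\zeta(0)=z$, such that
$$g(\zeta(\cdot))\xi\cdot\xi\ \text{ is a nonzero constant},\qquad g(z)\xi\cdot\theta=0,\qquad \beta(z,\zeta'(0)\theta,\xi)\ne0. \tag{3}$$
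Let $s_*=10/7$ if $n=2$, $s_*=7/4$ if $n=3$, and $s_*=n/2$ if $n\ge4$.

**Theorem 2.**

(a) There is a nonzero polynomial $\Gamma$ in the quadratic Taylor coefficients of $g$ and the cubic Taylor coefficients of $N$ such that (1) is amplifying whenever $\Gamma\ne0$.

(b) Suppose (1) is amplifying, $s_*<s\le s_0$, and $1<q<\infty$. Then, outside a meagre subset of a small ball about $0$ in $B^s_{2,q}$, no datum has a distributional solution in $L^\infty([0,T];B^s_{2,\infty})$ for any $T>0$.

Well-posedness in [IPT] includes persistence of higher regularity. In that sense, small data well-posedness in $H^s$ for any $s\le s_0$ would give an $H^{s_0}$ solution for every small $H^{s_0}$ datum. Theorem 2 with $q=2$ excludes this.

**Corollary 3.** A generic equation (1) is well-posed for small data in $H^s$, in the sense of [IPT], if and only if $s>s_0$. Among the spaces $B^{s_0}_{2,q}$, $1\le q<\infty$, only $q=1$ is possible.

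This proves the sharpness conjecture for (1) and decides the endpoint. We do not address sharpness for (2), or large data.

### Method and credit

Controlling cubic terms by bilinear $L^2$ and linear $L^4$ bounds, with the source measured against the solution in $L^1$, is the strategy of [IT, IPT]. We replace their interaction Morawetz estimates by one linear norm, built from all bounded functions that increase along a cone of velocities. We call these functions *clocks*. They generalize the weights used in local smoothing estimates.

The metric perturbation is essentially dominated by the derivative of a clock. The level sets of that clock cut spacetime into $O(\lambda)$ slabs, on each of which a wave of frequency $\lambda$ obeys the flat Strichartz estimate. This is a global, curved version of summing over short time intervals, as in [BGT]. We also use Tao's frequency envelopes.

Theorem 2 rests on the Takeuchi–Mizohata mechanism [M]. Testing against wave packets is used for related purposes by Jeong–Oh [JO]. Kondo–Okamoto [KO] deduce nonexistence from the failure of Mizohata's condition in one dimension.

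## 2. Clocks and the bilinear estimate

The frequencies $\lambda,\mu,\nu,\Lambda\ge1$ are dyadic. The multiplier $P_{\le\lambda}$ has symbol $\psi(\xi/\lambda)$, where $0\le\psi\le1$ is smooth and radial, equals $1$ for $|\xi|\le1$, and vanishes for $|\xi|\ge2$. Put $P_1=P_{\le1}$ and $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$. We write
$$u_\lambda=P_\lambda u,\qquad u^y(x)=u(x-y),\qquad Du=(u,\nabla u),\qquad \mathcal L=i\partial_t+\Delta_G.$$
In Sections 2–5, $I=[t_0,t_1]$ and $\|\cdot\|_p$ is the norm of $L^p(I\times\mathbb R^n)$. Constants never depend on $I$.

The flat Strichartz estimates [KT] hold in every signature, locally uniformly in the invertible matrix $G$, because the dispersive estimate does. We use the pairs $(\infty,2)$ and $(4,\frac{2n}{n-1})$ together with Bernstein's inequality. If $w$ has frequencies $\lesssim\lambda$, $t\in I$ and $\omega=\lambda^{(n-2)/4}$, they give
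$$\|w\|_{L^\infty L^2}+\omega^{-1}\|w\|_4\lesssim\|w(t)\|_{L^2}+\min\big(\|\mathcal Lw\|_{L^1L^2},\ \omega\|\mathcal Lw\|_{4/3}\big). \tag{4}$$

Let $\kappa=1/20$. A small constant $\delta=\delta(n)\le1/100$ will be fixed in Section 3. Using a smooth partition of unity, write $P_\lambda=\sum_{Q\in\mathcal Q_\lambda}P_Q$. Here $\mathcal Q_\lambda$ consists of $O(1)$ balls of radius $\delta\lambda$, whose centres $\xi_Q$ lie in the support of the symbol of $P_\lambda$, and $P_Q$ localizes to $Q$. Let $\tilde P_Q$ be a multiplier whose symbol is a real bump equal to $1$ on $2Q$ and supported in $3Q$.

A *$Q$-wave* is a function in $C(I;L^2)$ with Fourier support in $3Q$. Put $T_Q=\partial_t+2G\xi_Q\cdot\nabla$. A *$Q$-clock* is a Lipschitz function $\Phi:I\times\mathbb R^n\to[0,1]$ such that
$$T_Q\Phi\ge\kappa\lambda|\nabla\Phi|\quad\text{a.e.}$$
Clocks are preserved by spatial translations, by averages of total mass at most one, and by composition with smooth nondecreasing maps into $[0,1]$. Define
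$$\|v\|_{X_Q}^2=\|v\|_{L^\infty L^2}^2+\sup_\Phi\iint T_Q\Phi\,|v|^2,\qquad \|v\|_{S_Q}=\|v\|_{X_Q}+\lambda^{-\alpha/2}\|v\|_4,$$
$$\|f\|_{Y_Q}=\sup\Big\{\iint|f||w| :\ w\text{ a $Q$-wave},\ \|w\|_{S_Q}\le1\Big\}.$$
These norms are translation invariant and monotone in the modulus of the function. Hence spatial convolution with a finite measure is bounded on each of them. For every clock,
$$\iint|\nabla\Phi|\,|v||w|\le(\kappa\lambda)^{-1}\|v\|_{X_Q}\|w\|_{X_Q}. \tag{5}$$

Call $Q\in\mathcal Q_\lambda$ and $Q'\in\mathcal Q_\mu$ *transversal* if $|\xi_Q-\xi_{Q'}|\ge\kappa\max(\lambda,\mu)$. This holds whenever $\lambda$ and $\mu$ differ by a factor of at least $8$.

**Lemma 4.** Let $Q\in\mathcal Q_\lambda$ and $Q'\in\mathcal Q_\mu$ be transversal, and let $u$ be a $Q'$-wave with $\|u\|_{X_{Q'}}\le1$. Then there is a $Q$-clock $\Phi$ with
$$|u|^2\lesssim\mu^{n-1}\max(\lambda,\mu)^{-1}\,T_Q\Phi\quad\text{a.e.}$$

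*Proof.* Put $\Lambda=\max(\lambda,\mu)$. Let $e$ be the unit vector in the direction $G(\xi_Q-\xi_{Q'})$, and set $c=2G\xi_Q\cdot e$ and $c'=2G\xi_{Q'}\cdot e$. Then $c-c'\ge2\kappa\Lambda$. The function
$$\rho(t,z)=\int_{x\cdot e=z}|u(t,x)|^2$$
is bounded, continuous, and Lipschitz in $z$. Bernstein's inequality on hyperplanes gives $|u(t,x)|^2\lesssim\mu^{n-1}\rho(t,x\cdot e)$.

Call a Lipschitz path $\gamma:I\to\mathbb R$ admissible if $|\gamma'-c|\le\kappa\lambda$. Such a path has $\gamma'-c'\ge\kappa\Lambda$. So $\Theta(\gamma(t)-x\cdot e)$ is a $Q'$-clock for every smooth nondecreasing Lipschitz $\Theta:\mathbb R\to[0,1]$. Letting $\Theta'$ tend to a Dirac mass, we obtain
$$\kappa\Lambda\int_I\rho(t,\gamma(t))\,dt\le1.$$
Now define
$$\varphi(t,z)=\sup\Big\{\int_{t_0}^t\rho(\tau,\gamma(\tau))\,d\tau:\ \gamma\text{ admissible},\ \gamma(t)=z\Big\}.$$
Then $0\le\kappa\Lambda\varphi\le1$. Translating paths shows that $\varphi$ is Lipschitz in $z$. Extending and truncating paths then shows that it is Lipschitz in $t$.

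Extend a path by a segment of slope $c\pm\kappa\lambda$. At each point of differentiability of $\varphi$ this gives
$$\varphi_t+c\varphi_z\ge\rho+\kappa\lambda|\varphi_z|.$$
Thus $\Phi=\kappa\Lambda\,\varphi(t,x\cdot e)$ has the required properties. ∎

Let $v$ be a $Q$-wave and $u$ a $Q'$-wave, with $\mu\le\lambda$ and both $S$ norms at most one. Then
$$\|uv\|_2\lesssim\mu^\alpha\lambda^{-1/2}\ \text{ if $Q,Q'$ are transversal},\qquad \|uv\|_2\lesssim\mu^\alpha\ \text{ always}. \tag{6}$$
The first bound follows from Lemma 4. If the balls are not transversal, then $\mu\approx\lambda$, and the second bound follows from the $L^4$ norms.

## 3. The linear estimate

To construct solutions later, we allow a regularization. Let $\Pi$ be the identity or some $P_{\le\Lambda}$, and put $A_j=\Pi\partial_j$. All constants are independent of $\Pi$.

**Proposition 5.** There is $\eta>0$ with the following property. Let $Q\in\mathcal Q_\lambda$. Let $\mathsf h(t,x)$ be a real symmetric matrix such that, for some $Q$-clock $\Phi_*$,
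$$\|\mathsf h\|_\infty\le\eta,\qquad |\mathsf h|\le\lambda^{-1}T_Q\Phi_*+h_*,\qquad \|h_*\|_2\le\eta\lambda^{-2-\alpha}. \tag{7}$$
Suppose $v\in C^1(I;L^2)$ has Fourier support in $Q$, and $\mathcal Lv+A_j(\mathsf h^{jk}A_kv)=f\in L^1L^2$. Then
$$\|v\|_{S_Q}\lesssim\|v(t_0)\|_{L^2}+\|f\|_{Y_Q}.$$

*Proof.* We drop the subscript $Q$ from norms. A $Q$-wave in $C^1(I;L^2)$ has finite $S$ norm, as one sees by integrating $T_Q$ by parts.

Put $R_k=\partial_k-i(\xi_Q)_k$. For $C^1$ $Q$-waves $v,w$ and a bounded real Lipschitz function $\chi$, differentiating $\int\chi v\bar w\,dx$ gives
$$\iint T_Q\chi\,v\bar w=\Big[\int\chi v\bar w\Big]_{t_0}^{t_1}+i\iint\chi\big(\mathcal Lv\,\bar w-v\,\overline{\mathcal Lw}\big)+i\iint G^{jk}\partial_j\chi\big(R_kv\,\bar w-v\,\overline{R_kw}\big). \tag{8}$$
The equation for $v$ gives
$$\iint\chi\,\mathcal Lv\,\bar w=\iint\chi f\bar w+\iint\chi\,\mathsf h^{jk}A_kv\,\overline{A_jw}+\iint\mathsf h^{jk}A_kv\,\overline{[A_j,\chi]w}. \tag{9}$$

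On $Q$-waves, $R_k$ and $A_k$ are convolutions with kernels of mass at most $C_n\delta\lambda$ and $C_n\lambda$ respectively. Here $C_n$ is independent of $\delta$. Moreover,
$$|[A_j,\chi]w|\le\int|\nabla\chi|^y\,|w|^{y'}\,dm(y,y')$$
for a measure $m$ of mass at most $C_n$. This is clear if $\Pi=1$. Otherwise it follows from the mean value theorem, since the kernel $K$ of $\Pi$ satisfies $\int|y||\nabla K|\le C_n$.

By (5), if $|\nabla\chi|\le|\nabla\Phi|$ for some clock $\Phi$, the last terms of (8) and (9) are therefore at most
$$C_n(\delta+\eta)\|v\|_X\|w\|_X. \tag{10}$$

*Step 1: the $X$ norm.* Take $w=v$. The middle term of (9) is then real, so it cancels in (8). Choose first $\chi=1$, on subintervals $[t_0,t]$, and then let $\chi$ be an arbitrary clock. Fix $\delta$ so small that (10) can be absorbed for all $\eta\le\delta$. We obtain
$$\|v\|_X^2\lesssim\|v(t_0)\|_{L^2}^2+\iint|f||v|. \tag{11}$$
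This step applies to every $C^1$ $Q$-wave.

*Step 2: one slab.* Choose $0\le\chi\in C_c^\infty(-1,1)$ with $\sum_{l\in\mathbb Z}\chi(\cdot-l)=1$. Choose a smooth $\Theta:\mathbb R\to[0,1]$ with $\Theta'>0$. For $l=0,\dots,\lambda$ put
$$\chi_l=\chi(\lambda\Phi_*-l),\qquad \Phi_l=\Theta(\lambda\Phi_*-l).$$
The $\chi_l$ sum to $1$, and at most two are nonzero at any point. Each $\Phi_l$ is a clock, and
$$|\nabla\chi_l|\lesssim|\nabla\Phi_l|,\qquad |T_Q\chi_l|+\lambda\chi_lT_Q\Phi_*\lesssim T_Q\Phi_l.$$

Let $H$ be a test function with $\|H\|_{4/3}\le1$, and solve $\mathcal Lw=\tilde P_QH$, $w(t_1)=0$. By (4), $\|w\|_{L^\infty L^2}\lesssim\omega$ and $\|w\|_4\lesssim\omega^2$. By (11) with $\mathsf h=0$, $\|w\|_X\lesssim\omega$. Since $\omega\le\lambda^{\alpha/2}$, we get $\|w\|_S\lesssim\omega$.

Apply (8) and (9) with $\chi_l$. By (7), the middle term of (9) is bounded by
$$\iint\big(C\lambda^{-2}T_Q\Phi_l+h_*\big)|Av||Aw|\lesssim\|v\|_X\|w\|_X+\eta\|v\|_S\|w\|_S.$$
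Solve (8) for $\iint\chi_lv\,\overline{\mathcal Lw}$. Each remaining term is $\lesssim(\|v\|_X+\|f\|_Y)\|w\|_S$. By duality,
$$\|\tilde P_Q(\chi_lv)\|_4\lesssim\omega\mathcal M,\qquad \mathcal M=\|v\|_X+\|f\|_Y+\eta\|v\|_S. \tag{12}$$

*Step 3: summing the slabs.* Let $\tilde K$ be the kernel of $\tilde P_Q$. Since $\tilde P_Qv=v$,
$$\chi_lv-\tilde P_Q(\chi_lv)=\int\tilde K(y)(\chi_l-\chi_l^y)\,v^y\,dy.$$
At any point at most four of the differences $\chi_l-\chi_l^y$ are nonzero, and each has modulus at most $1$. Hence
$$\sum_l|\chi_l-\chi_l^y|^4\lesssim\lambda|\Phi_*-\Phi_*^y|\le\lambda|y|\int_0^1|\nabla\Phi_*|^{\tau y}\,d\tau.$$
We have $\int(1+\lambda|y|)|\tilde K|\lesssim1$. So Hölder's inequality, (5), and Bernstein's inequality give
$$\sum_l\|\chi_lv-\tilde P_Q(\chi_lv)\|_4^4\lesssim\lambda^{-1}\|v\|_\infty^2\|v\|_X^2\lesssim\lambda^{n-1}\|v\|_X^4.$$
Together with (12) and $\lambda\omega^4=\lambda^{n-1}$, this yields
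$$\|v\|_4^4\lesssim\sum_l\|\chi_lv\|_4^4\lesssim\lambda^{n-1}\mathcal M^4.$$
Thus $\|v\|_S\lesssim\mathcal M$, and for small $\eta$ we get $\|v\|_S\lesssim\|v\|_X+\|f\|_Y$. Combine this with (11) and $\iint|f||v|\le\|f\|_Y\|v\|_S$. ∎

## 4. The trilinear estimate

Define
$$[v]_\lambda=\sum_{Q\in\mathcal Q_\lambda}\|P_Qv\|_{S_Q},\qquad \|u\|_{\mathcal S}=\sum_\lambda\lambda^{s_0}[u]_\lambda.$$
Note that $[Dv]_\lambda\lesssim\lambda[v]_\lambda$. In this section we assume $\|u\|_{\mathcal S}\le\varepsilon\le1$, so that $\|u\|_\infty\lesssim\varepsilon$. Fix an integer $M\ge\max(s_1,n+4)+2$ and set
$$e_\lambda=\sum_\nu\min(1,\nu/\lambda)^M[u]_\nu\le\varepsilon\lambda^{-s_0}.$$
A *coefficient* is a spatial translate of $F(u)$, where $F$ is smooth and $F(0)=0$. Constants may depend on $F$.

**Lemma 6.** Let $a$ be a coefficient, let $Q\in\mathcal Q_\lambda$, and let $w$ be a $Q$-wave with $\|w\|_{S_Q}\le1$.

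(i) There is a $Q$-clock $\Phi$ with $|u|^2\le C\varepsilon^2\lambda^{-1}T_Q\Phi+h_*$, where $\|h_*\|_2\lesssim\varepsilon^2\lambda^{-2-\alpha}$.

(ii) $\|aw\|_2\lesssim\varepsilon\lambda^{-1/2}$.

(iii) For every $\Lambda$, we have $\|P_{>\Lambda}a\|_4\lesssim\varepsilon\Lambda^{-1-\alpha/2}$ and $\|wP_{>\Lambda}a\|_2\lesssim\lambda^\alpha e_\Lambda$.

*Proof.* (i) Write $u=u_{\rm lo}+u_{\rm hi}$, where $u_{\rm lo}=\sum_{\mu\le\lambda/8}u_\mu$. Then $\|u_{\rm hi}\|_4\lesssim\varepsilon\lambda^{-1-\alpha/2}$, and we take $h_*=2|u_{\rm hi}|^2$. Lemma 4 provides $Q$-clocks $\Phi_{Q'}$ with
$$|u_{\rm lo}|\lesssim\lambda^{-1/2}\sum_{\mu\le\lambda/8}\ \sum_{Q'\in\mathcal Q_\mu}\sigma_{Q'}(T_Q\Phi_{Q'})^{1/2},\qquad \sigma_{Q'}=\mu^\alpha\|P_{Q'}u\|_{X_{Q'}}.$$
Since $\sum\sigma_{Q'}\le\varepsilon$, the function $\Phi=\varepsilon^{-1}\sum\sigma_{Q'}\Phi_{Q'}$ is a clock. Cauchy–Schwarz gives (i).

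(ii) This follows from (i), translation invariance, and $|F(u)|\lesssim|u|$.

(iii) We may assume $a=F(u)$. Meyer's telescoping argument gives
$$a=\sum_{\nu\le\Lambda/8}m_\nu u_\nu+O\Big(\sum_{\nu>\Lambda/8}|u_\nu|\Big),\qquad m_\nu=\int_0^1F'\Big(\sum_{\mu<\nu}u_\mu+\tau u_\nu\Big)d\tau.$$
After applying $P_{>\Lambda}$, we may replace $m_\nu$ by $P_{>\Lambda/4}m_\nu$. This function is $O((\nu/\Lambda)^M)$, because $\|\nabla^Mm_\nu\|_\infty\lesssim\nu^M$. So $P_{>\Lambda}a=P_{>\Lambda}\tilde a$, where
$$|\tilde a|\lesssim\sum_\nu\min(1,\nu/\Lambda)^M|u_\nu|.$$
Now use $\|u_\nu\|_4\le\nu^{\alpha/2}[u]_\nu$ for the first claim, and the second bound in (6) for the other. ∎

**Lemma 7.** Let $a$ be a coefficient. Let $v_1,v_2$ be waves, or conjugates of waves, of $S$ norm at most one and of frequencies $\mu,\nu$. Let $Q\in\mathcal Q_\lambda$, and order $\lambda,\mu,\nu$ as $\Lambda_1\ge\Lambda_2\ge\Lambda_3$. Then
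$$\|\tilde P_Q(av_1v_2)\|_{Y_Q}\lesssim\varepsilon\Lambda_1^{-s_0}(\Lambda_2\Lambda_3)^\alpha. \tag{13}$$
If $\Lambda_2\le\Lambda_1/32$, the factor $\varepsilon\Lambda_1^{-s_0}$ can be replaced by $e_{\Lambda_1}$.

*Proof.* By translation invariance it suffices to bound $\iint|av_1v_2w|$ for $Q$-waves $w$ with $\|w\|_{S_Q}\le1$. Label the three waves $w_1,w_2,w_3$, with frequencies $\Lambda_1,\Lambda_2,\Lambda_3$ and balls $Q_1,Q_2,Q_3$. Suppose $\Lambda_1\ge8$ and
$$|\xi_1\pm\xi_2\pm\xi_3|>\Lambda_1/4\quad\text{for all }\xi_i\in3Q_i\text{ and all signs}. \tag{14}$$
Then we may first replace $a$ by $a_>=P_{>\Lambda_1/8}a$ without changing $\tilde P_Q(av_1v_2)$.

*Case 1: $\Lambda_2\le\Lambda_1/32$.* Then (14) holds. By Lemma 6(iii) and (6),
$$\|a_>w_2\|_2\|w_1w_3\|_2\lesssim e_{\Lambda_1}(\Lambda_2\Lambda_3)^\alpha.$$

*Case 2: $\Lambda_2>\Lambda_1/32$, and $Q_3$ is transversal to $Q_i$ for some $i\in\{1,2\}$.* Let $j=3-i$. By Lemma 6(ii) and (6),
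$$\|aw_j\|_2\|w_iw_3\|_2\lesssim\varepsilon\Lambda_1^{-1}\Lambda_3^\alpha.$$

*Case 3: $Q_3$ is transversal to neither $Q_1$ nor $Q_2$.* All three frequencies are comparable. If $\Lambda_1<8$, use four $L^4$ norms. Otherwise, each sum in (14) lies within $(3\kappa+9\delta)\Lambda_1<\Lambda_1/4$ of an odd multiple of $\xi_{Q_1}$. Since $|\xi_{Q_1}|\ge\Lambda_1/2$, (14) holds. Hence the integral is at most
$$\|a_>\|_4\prod_i\|w_i\|_4\lesssim\varepsilon\Lambda_1^{-1-\alpha/2}\Lambda_1^{3\alpha/2}=\varepsilon\Lambda_1^{\alpha-1}.\qquad∎$$

## 5. Proof of Theorem 1

We work on $I=[0,T]$. Negative times follow by considering $\overline{u(-t)}$. A function is *regular* if it lies in $C(I;H^{n+3})$.

An expression such as $a\,Du\,Dv$ means a finite sum of products of a coefficient, a component of $Du$, and a component of $Dv$, with conjugates allowed. By Taylor's formula, $N(u,\nabla u)$ has the form $a\,Du\,Du$.

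### Frequency localization

Let $u$ be regular, with $\|u\|_{\mathcal S}\le\varepsilon$ and $\varepsilon$ small. Suppose $v\in C(I;H^2)\cap C^1(I;L^2)$ solves
$$\mathcal Lv+A_j\big(h^{jk}(u)A_kv\big)=f. \tag{15}$$
We claim that
$$\|P_Qv\|_{S_Q}\lesssim\|P_Qv(0)\|_{L^2}+\|P_Qf\|_{Y_Q}+\sup_{y,y'}\big\|\tilde P_Q\big((\nabla h(u))^y(\nabla v)^{y'}\big)\big\|_{Y_Q}. \tag{16}$$
Here $\nabla h(u)=h'(u)\nabla u$ has the form $a\,Du$.

Let $K_Q$ be the kernel of $P_Q$. Let $K_0$ be the kernel of the multiplier $\psi(2\xi/(\delta\lambda))$, and put $\mathsf h=K_0*h(u)$. Since $|h(u)|\lesssim|u|^2$, Lemma 6(i) shows that $\mathsf h$ satisfies (7). We have
$$\big(\mathcal L+A_j\mathsf h^{jk}A_k\big)P_Qv=P_Qf-A_jE^j,$$
where
$$E^j=P_Q\big(h^{jk}(u)A_kv\big)-\mathsf h^{jk}P_QA_kv=\iint K_Q(y)K_0(y')\big(h^{jk}(u)^y-h^{jk}(u)^{y'}\big)(A_kv)^y\,dy\,dy'.$$
The first formula shows that $E^j=\tilde P_QE^j$. The second, with the fundamental theorem of calculus, expresses $E^j$ as a superposition of products $(\nabla h(u))^y(\nabla v)^{y'}$ of total mass $O(\lambda^{-1})$. Since $A_j$ costs a factor $\lambda$, Proposition 5 gives (16).

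Proposition 5 with $\mathsf h=0$ also gives the crude bound
$$[v]_\lambda\lesssim\|v_\lambda(t_0)\|_{L^2}+\|\mathcal Lv_\lambda\|_{L^1L^2}. \tag{17}$$

### A priori bounds

Let $u$ be a regular solution of
$$\mathcal Lu+A_j\big(h^{jk}(u)A_ku\big)=\Pi N(u,\nabla u),\qquad u(0)=u_0. \tag{18}$$
Assume first that $\|u\|_{\mathcal S}\le\varepsilon$. Both source terms in (16), with $v=u$, are controlled by expressions $\tilde P_Q(a\,Du\,Du)$, with translations allowed. Decompose the last two factors into frequencies $\mu\le\nu$. By Lemma 7 their total contribution is at most a constant times
$$e_\lambda\sum_{\mu\le\nu\le\lambda/32}(\mu\nu)^{s_0}[u]_\mu[u]_\nu+\varepsilon\sum_{\nu>\lambda/32}[u]_\nu\sum_{\mu\le\nu}\mu^{s_0}[u]_\mu\lesssim\varepsilon^2e_\lambda.$$
Thus
$$[u]_\lambda\lesssim\|P_\lambda u_0\|_{L^2}+\varepsilon^2\sum_\nu\min(1,\nu/\lambda)^M[u]_\nu. \tag{19}$$

Define the envelope
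$$c_\lambda(u_0)=\sum_\nu\min\big(\nu/\lambda,(\nu/\lambda)^{M-1}\big)\|P_\nu u_0\|_{L^2}.$$
It is subadditive in $u_0$. Young's inequality gives
$$\|\lambda^sc_\lambda\|_{\ell^q}\lesssim\|u_0\|_{B^s_{2,q}}\qquad(1<s<M-1). \tag{20}$$

For $\sigma>0$ put $\tilde c_\lambda=c_\lambda+\sigma/\lambda$. Then $\lambda\tilde c_\lambda$ is nonincreasing and $\lambda^{M-1}\tilde c_\lambda$ is nondecreasing. Hence $\sum_\nu\min(1,\nu/\lambda)^M\tilde c_\nu\le3\tilde c_\lambda$. By (19), the finite number $m=\sup_\lambda[u]_\lambda/\tilde c_\lambda$ satisfies $m\lesssim1+\varepsilon^2m$. Fix $\varepsilon$ small and let $\sigma\to0$. We get
$$[u]_\lambda\lesssim c_\lambda(u_0),\qquad \|u\|_{\mathcal S}\le C_1\|u_0\|_B. \tag{21}$$

We now remove the assumption $\|u\|_{\mathcal S}\le\varepsilon$ for $u_0\in\mathcal B$. Since $\mathcal Lu\in C(I;B)$, (17) gives a number $\tau>0$, independent of $t$, such that
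$$\|u\|_{\mathcal S([t,t+\tau]\cap I)}\le C_2\|u(t)\|_B+\varepsilon_0.$$
The $\mathcal S$ norm is subadditive in the interval and dominates the $L^\infty B$ norm. So a bound $C_1\varepsilon_0$ on $[0,t]$ implies a bound $(C_1+C_1C_2+1)\varepsilon_0$ on $[0,t+\tau]\cap I$. If $\varepsilon_0$ is small this is at most $\varepsilon$, and (21) restores the bound $C_1\varepsilon_0$. Starting from $[0,\tau]$ and iterating, we obtain (21) for every regular solution of (18) with $u_0\in\mathcal B$.

### Differences

**Lemma 8.** Let $u$ and $v$ be as in (15), with $\Pi=1$ and $\varepsilon$ small. Suppose $f$ is a finite sum of terms of the forms
$$a\,Du\,Dv,\qquad \partial_j(a\,Du\,v),\qquad O(|Du|^2|v|).$$
Then $\|v\|_{L^\infty L^2}\lesssim\|v(0)\|_{L^2}$.

*Proof.* By (17), the sequence $[v]_\lambda$ lies in $\ell^2$. Consider the first two forms and the last term of (16). By (13), the pair $u_\mu,v_\nu$ contributes at most a constant times
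$$\varepsilon\Lambda_1^{-s_0}(\Lambda_2\Lambda_3)^\alpha\,\mu\Lambda_1[u]_\mu[v]_\nu\le\varepsilon\min(\lambda/\nu,\nu/\lambda)^\alpha\,\mu^{s_0}[u]_\mu[v]_\nu.$$

For the third form, (6) shows that every $Q$-wave $w$ satisfies $\|w\,Du\|_2\lesssim\gamma_\lambda\|w\|_{S_Q}$, where
$$\gamma_\lambda=\varepsilon\lambda^{-1/2}+\sum_{\mu>\lambda/8}(\lambda/\mu)^\alpha\mu^{s_0}[u]_\mu,\qquad \sum_\lambda\gamma_\lambda\lesssim\varepsilon.$$
By Cauchy–Schwarz, the third form therefore contributes $\lesssim\gamma_\lambda\sum_\nu\gamma_\nu[v]_\nu$.

Summing, we obtain $\|[v]_\lambda\|_{\ell^2}\lesssim\|v(0)\|_{L^2}+\varepsilon^2\|[v]_\lambda\|_{\ell^2}$, and the last term is absorbed. ∎

Let $u^1,u^2$ be regular solutions of (1) with data in $\mathcal B$. Their difference $v$ solves (15) with metric $g(u^1)$ and source
$$f=N(u^1,\nabla u^1)-N(u^2,\nabla u^2)-\partial_j\big((h^{jk}(u^1)-h^{jk}(u^2))\partial_ku^2\big).$$
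This has the form required in Lemma 8, with $u$ the pair $(u^1,u^2)$. Therefore
$$\|u^1-u^2\|_{L^\infty L^2}\lesssim\|u^1(0)-u^2(0)\|_{L^2}. \tag{22}$$

### Existence, continuity and scattering

Let $u_0\in\mathcal B\cap H^\infty$ and $\Pi=P_{\le\Lambda}$. The nonlinear terms of (18) are locally Lipschitz on $H^{n+3}$. So there is a local solution, which continues as long as this norm stays bounded. By (20) and (21), it is global and bounded in $L^\infty H^{n+4}$, uniformly in $\Lambda$. Its time derivative is bounded in $L^\infty H^{n+2}$. By local compactness, a subsequence converges as $\Lambda\to\infty$ to a global solution of (1) with the same bounds. This solution is regular.

For general $u_0\in\mathcal B$, take the solutions with data $P_{\le\Lambda}u_0$. They are Cauchy in $L^\infty L^2$ by (22). By (21) they satisfy
$$\|u_\lambda\|_{L^\infty L^2}+\lambda^{-\alpha/2}\|u_\lambda\|_{L^4(\mathbb R^{1+n})}\lesssim c_\lambda(u_0). \tag{23}$$
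By (20), they converge in $C_b(\mathbb R;Z)$ whenever $u_0\in Z$. The limit solves (1) and satisfies (22) and (23).

If a sequence of data converges in $Z$, then (20) and subadditivity show that the high-frequency tails of their envelopes are uniformly small. Together with (22), this proves continuity. Items 1, 2, 3 and 5 follow.

By (23), $Du\in L^4(\mathbb R^{1+n})$. Since $|h(u)\nabla u|+|N|\lesssim|Du|^3$, we have $\mathcal Lu_\lambda\in L^{4/3}(\mathbb R^{1+n})$ for each $\lambda$. By (4), $e^{-it\Delta_G}u_\lambda(t)$ is Cauchy in $L^2$ as $t\to\pm\infty$. The bound (23) upgrades this to convergence of $e^{-it\Delta_G}u(t)$ in $Z$. Continuity of the limits follows from item 1.

### Equation (2)

For $w=(w_0,\dots,w_n)$ consider the system
$$\big(i\partial_t+g^{jk}(w)\partial_j\partial_k\big)w_0=N(w),$$
$$\big(i\partial_t+g^{jk}(w)\partial_j\partial_k\big)w_l=\partial_l\big(N(w)\big)-\partial_l\big(g^{jk}(w)\big)\partial_jw_k\qquad(1\le l\le n).$$
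In divergence form it is of type (1). It is satisfied by $(u,\nabla u)$ whenever $u$ is a sufficiently smooth solution of (2).

Conversely, let $w$ be a regular solution with small datum $(u_0,\nabla u_0)$. The functions $v_l=w_l-\partial_lw_0$ vanish initially and satisfy
$$\big(i\partial_t+g^{jk}(w)\partial_j\partial_k\big)v_l=-\partial_l\big(g^{jk}(w)\big)\partial_jv_k.$$
Lemma 8 gives $v=0$, so $w_0$ solves (2). The relation $w_l=\partial_lw_0$ passes to limits. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

In this section $\|\cdot\|_p$ is a spatial norm. We use two standard facts [BCD, Chapter 2], valid for $s>n/2$. First, a smooth $F$ with $F(0)=0$ satisfies $\|F(f)\|_{B^s_{2,q}}\le C(F,\|f\|_\infty)\|f\|_{B^s_{2,q}}$. Second, $B^s_{2,\infty}\cdot B^\sigma_{2,\infty}\subset B^\sigma_{2,\infty}$ for $0<\sigma\le s$.

### Part (a)

For small real $z>0$, take $\xi=e_1$ and $\theta=e_2-(g^{12}/g^{11})(z)\,e_1$. Let $\zeta$ solve
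$$\zeta'=i\,\partial_{\bar z}g^{11}(\zeta),\qquad \zeta(0)=z.$$
Then $g^{11}(\zeta)$ is constant, so the first two conditions of (3) hold. Taylor expansion gives
$$\beta(z,\zeta'(0)\theta,\xi)=\Gamma z^2+O(z^3),$$
where $\Gamma$ is a polynomial in the stated coefficients. For $g=(1+|u|^2)G$ and $N=i\bar u\,\partial_1u\,\partial_2u$, one finds $\Gamma=G^{11}\ne0$. This proves (a).

### Part (b)

**Step 1: reduction.** Choose the ball in $B^s_{2,q}$ so small that $g(u_0)$ is uniformly close to $G$ on it. For $R\in\mathbb N$, let $\mathcal E_R$ be the set of data having a solution on $[0,1/R]$ with $\|u\|_{L^\infty B^s_{2,\infty}}\le R$.

Such solutions are bounded in $L^\infty$. Also $Du$ is bounded in $L^4$ if $n\ge3$, and in $L^{7/2}$ if $n=2$. Hence $u_t$ is bounded in $H^{-1}$. By compactness in $C_t(H^1_{\rm loc}\cap L^\infty_{\rm loc})$, the set $\mathcal E_R$ is closed.

It suffices to show that $\mathcal E_R$ has no interior point in our ball. Suppose instead that it contains a ball of radius $\varrho$ about some $\phi_0\in C_c^\infty$, lying inside our ball. Fix a large number $K$.

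**Step 2: an amplifying background.** Fix a real $\chi\in C_c^\infty$ equal to $1$ for $|x|\le4$. After translating, assume that $\phi_0$ and $\chi$ have disjoint supports. Choose $z,\xi,\theta,\zeta$ as in (3), with $z$ so small that $\|z\chi\|_{B^s_{2,q}}<\varrho/4$ and $V_0=2g(z)\xi$ has length at most $3$.

Let $\pi$ be the orthogonal projection onto $V_0^\perp$, a hyperplane containing $\theta$. For $A\in\mathbb R$ and $J\in\mathbb N$ put
$$f=\frac AJ\sum_{j=1}^Jf_j,\qquad f_j=(\theta\cdot x)\,\chi(x)\,\chi(2^j\pi x),\qquad \phi=\phi_0+z\chi+\big(\zeta(f)-z\big).$$
We have $\|f_j\|_{H^k}\lesssim2^{j(k-s_0)}$ for all $k\ge0$. So $\mu^{s_0}\|P_\mu f_j\|_2\lesssim\min(\mu2^{-j},2^j/\mu)$, and hence
$$\|f\|_{B^{s_0}_{2,q}}\lesssim|A|\,J^{1/q-1}.$$

On the segment $\Sigma=[0,1]V_0$ we have $\phi=z$ and $\nabla\phi=A\zeta'(0)\theta$. By (3), we can choose $A$, independently of $J$, so that $\operatorname{Re}\,\xi\cdot b(\phi,\nabla\phi)<-K$ on $\Sigma$. Since $q>1$, we can then choose $J$ so large that $\zeta(f)$ is defined and $\|\phi-\phi_0\|_{B^s_{2,q}}<\varrho/2$.

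Now $\phi\in C_c^\infty$, and in a neighbourhood $\Omega$ of $\Sigma$,
$$g(\phi)\xi\cdot\xi\equiv E\ne0,\qquad \operatorname{Re}\,\xi\cdot b(\phi,\nabla\phi)\le-K. \tag{24}$$
The segment $\Sigma$ is an integral curve of $V=2g(\phi)\xi$. Choose $a_0\in C_c^\infty$ with $\|a_0\|_2=1$, supported so near $0$ that the flow of $V$ keeps its support in $\Omega$ up to time $1$.

There is $c=c(s)>0$ such that, for all large dyadic $\lambda$,
$$u_0=\phi+c\varrho\,\lambda^{-s}a_0e^{i\lambda x\cdot\xi}\in\mathcal E_R.$$
Let $u$ be a corresponding solution, restricted to $[0,T]$ with $T=1/\lambda$. Write (1) as $u_t=\mathcal A(u)$, and put
$$U=\phi+t\mathcal A(\phi),\qquad r=u-U.$$
From now on $\lambda\to\infty$. Implicit constants may depend on $\phi,a_0,R$.

**Step 3: we have**
$$\sup_{[0,T]}\|r\|_2=o(1/\lambda),\qquad \sup_{[0,T]}\|Dr\|_2=o(1). \tag{25}$$

First, $\|r\|_{H^{-1}}\lesssim T$. By interpolation, $r\to0$ in $L^\infty H^\sigma$ for every $\sigma<s$. This gives the second claim. Next,
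$$r_t=i\partial_j\big(g^{jk}(u)\partial_kr\big)+O\big(|Dr|+|\nabla r|^2\big)+\big(\mathcal A(U)-\mathcal A(\phi)\big).$$
The last term is $O(T)$ in $L^2$. The $L^2$ energy identity is valid because $r\in L^\infty H^1$ and $r_t\in L^\infty H^{-1}$. Since $\|r(0)\|_2\lesssim\lambda^{-s}=o(T)$, it gives
$$\sup_{[0,T]}\|r\|_2\le o(T)+C\int_0^T\|\nabla r\|_4^2\,dt. \tag{26}$$
If $n\ge3$, then $s>1+n/4$. So $\|\nabla r\|_4=o(1)$, and (25) follows.

If $n=2$, we use a short-time Strichartz estimate. The function $u$ is bounded in $H^{10/7}\subset C^{3/7}$, and
$$\big(i\partial_t+g^{jk}(u)\partial_j\partial_k\big)u_\mu=P_\mu N-[P_\mu\partial_j,h^{jk}(u)]\partial_ku.$$
The right side is $O(\mu^{1/7})$ in $L^2$, for the following reasons.

- $N$ is bounded in $L^{7/4}$, and Bernstein's inequality applies.
- On the part of $u$ with dyadic frequencies above $\mu/16$, the kernel bound for the commutator gives $\mu^{4/7}\mu^{-3/7}$.
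- On the remaining part $u_{\rm lo}$, only $P_{>\mu/8}h(u)$ contributes. This gives $\mu\cdot\mu^{-10/7}\|\nabla u_{\rm lo}\|_\infty\lesssim\mu^{1/7}$.

In particular $\|\partial_tu_\mu\|_2\lesssim\mu^{4/7}$. With Bernstein's inequality, this shows that $u$ is uniformly $C^{3/14}$ in time.

Take a time interval $I'\subset[0,T]$ of length $\mu^{-17/10}$ and a smooth partition of unity $\{\chi_m\}$ at spatial scale $\mu^{-7/10}$. On $I'\times\operatorname{supp}\chi_m$, the matrix $g(u)$ is within $O(\mu^{-3/10})$ of one of its values $g_m$. These constant matrices are uniformly invertible, since $\|u-\phi\|_\infty\to0$. At each time in $I'$,
$$\big\|(i\partial_t+\Delta_{g_m})(\chi_mu_\mu)\big\|_{\ell^2_mL^2_x}\lesssim\mu^{17/10-10/7}.$$
Applying (4) to each piece and summing gives $\|u_\mu\|_{L^4(I'\times\mathbb R^2)}\lesssim\mu^{-10/7}$.

For $\mu\ge\mu_0:=T^{-10/17}$, sum over $O(T\mu^{17/10})$ such intervals to get
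$$\|\nabla u_\mu\|_{L^4([0,T]\times\mathbb R^2)}\lesssim T^{1/4}\mu^{17/40-3/7}=T^{1/4}\mu^{-1/280}.$$
The smooth function $U$ satisfies the same bound. So the frequencies $\mu\ge\mu_0$ of $r$ contribute $o(T)$ to (26). The remaining part $r_{\rm lo}$ satisfies
$$\|\nabla r_{\rm lo}\|_4^2\lesssim\|r_{\rm lo}\|_{H^{3/2}}^2\lesssim\mu_0^{11/7}\|r\|_2\|r\|_{H^{10/7}}.$$
Since $T\mu_0^{11/7}=T^{9/119}\to0$, this contribution is absorbed into the left side of (26). This proves (25).

**Step 4: an adjoint wave packet.** We use the real pairing $(f,w)=\operatorname{Re}\int f\bar w$. The linearization of $\mathcal A$ at $U$ and its adjoint have the forms
$$\mathcal Cr=i\partial_j\big(g^{jk}(U)\partial_kr\big)+ib\cdot\nabla r+i\tilde b\cdot\nabla\bar r+\cdots,$$
$$\mathcal C^*w=-i\partial_j\big(g^{jk}(U)\partial_kw\big)+i\bar b\cdot\nabla w-i\tilde b\cdot\nabla\bar w+\cdots.$$
Here $b=b(U,\nabla U)$, the vector $\tilde b$ is smooth, and the dots denote terms of order zero with smooth coefficients.

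Put $\vartheta=\lambda x\cdot\xi-\lambda^2Et$ and $\tau=\lambda t\in[0,1]$. A *packet* is a function $k_+e^{i\vartheta}+k_-e^{-i\vartheta}$ with $k_\pm$ bounded in $C_c^\infty(\mathbb R^n)$, uniformly in $t$ and $\lambda$.

Write $g(U)=g(\phi)+tg_1+O(t^2)$, and let $b_0,\tilde b_0$ be the values of $b,\tilde b$ at $t=0$. Solve the transport equation
$$a_\tau+V\cdot\nabla a+\Big(\tfrac12\operatorname{div}V+i\tau\,g_1\xi\cdot\xi-\bar b_0\cdot\xi\Big)a=0,\qquad a(0)=a_0,$$
and set
$$w=ae^{i\vartheta}+\frac{\tilde b_0\cdot\xi}{2iE\lambda}\,\bar a\,e^{-i\vartheta}.$$
In $w_t+\mathcal C^*w$, the terms of order $\lambda^2$ cancel by (24). The terms of order $\lambda$ containing $e^{i\vartheta}$ cancel by the transport equation. Those containing $e^{-i\vartheta}$ cancel by the choice of the second summand of $w$. Hence $w_t+\mathcal C^*w$ is a packet.

By (24), we also have $\frac d{d\tau}\|a\|_2^2\le-2K\|a\|_2^2$. Therefore $\|w(T)\|_2\le e^{-K}+o(1)$.

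**Step 5: contradiction.** Taylor's formula gives
$$r_t=\mathcal Cr+\big(\mathcal A(U)-\mathcal A(\phi)\big)+\mathcal R.$$
Here $\mathcal R$ is a finite sum of terms $\partial_j(m\,r\,Dr)$ and $m\,Dr\,Dr$, where each $m$ is a smooth function of $(DU,r)$. By the product and composition estimates, $mr$ is bounded in $B^s_{2,\infty}$, and $m\,Dr$ is bounded in $B^{s-1}_{2,\infty}$.

A packet $W$ is bounded in $L^2\cap L^\infty$, and $P_{\le\lambda/4}W=O(\lambda^{-\infty})$ in these spaces. So $|(r,W)|\lesssim\lambda^{-s}$. Also, for $f_1,f_2$ bounded in $L^2$,
$$\Big|\int f_1f_2W\Big|\lesssim\|f_1\|_2\|P_{>\lambda/16}f_2\|_2+\|P_{>\lambda/16}f_1\|_2\|f_2\|_2+O(\lambda^{-\infty}).$$
Apply this with $f_1=mr$ or $m\,Dr$, and $f_2=Dr$. Since $w$ and $\lambda^{-1}\nabla w$ are packets, (25) gives
$$|(\mathcal R,w)|\lesssim\lambda^{2-s}\|r\|_2+\lambda^{1-s}\|Dr\|_2+O(\lambda^{-\infty})=o(\lambda^{1-s}).$$
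The smooth term $\mathcal A(U)-\mathcal A(\phi)$ pairs with $w$ to $O(\lambda^{-\infty})$. Thus $\frac d{dt}(r,w)=o(\lambda^{1-s})$ uniformly on $[0,T]$. Integrating,
$$(r,w)(T)=(r,w)(0)+o(\lambda^{-s})=\big(c\varrho+o(1)\big)\lambda^{-s}.$$

On the other hand, $(U,w)=O(\lambda^{-\infty})$. So
$$|(r,w)(T)|\le\|P_{>\lambda/4}u(T)\|_2\|w(T)\|_2+O(\lambda^{-\infty})\le\big(C_sRe^{-K}+o(1)\big)\lambda^{-s},$$
where $C_s$ depends only on $s$. Hence $c\varrho\le C_sRe^{-K}$. This is false for large $K$, because $c,\varrho,C_s,R$ do not depend on $K$.

Each $\mathcal E_R$ is therefore nowhere dense in the ball, and their union is meagre. ∎
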